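\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\BS}{\mathrm{BS}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\HH}{\mathbf{H}^2}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Measure equivalence of Baumslag--Solitar groups]{Measure equivalence of Baumslag--Solitar groups via the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
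Gaboriau, Poulin, Tserunyan, Tucker-Drob and Wr\'obel recently proved that the groups $\BS(p,q)$ with $|p|,|q|\neq 1$ and $|p|\neq|q|$ lie in a single measure equivalence class. We give a short and elementary proof. The Bass--Serre tree of each such group, divided by an explicit co-amenable subgroup, is quasi-isometric to the hyperbolic plane. Two rounds of edge slides turn any one of these quotient graphs into any other. This gives an equivariant quasi-isometry between the groups, and averaging it gives a coupling. The coupling has bounded cocycles, so the groups are even uniformly measure equivalent. The argument also recovers the classification of the generalized Baumslag--Solitar groups of rank $1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \textbf{Baumslag--Solitar groups} \cite{BS} are the following HNN extensions of $\Z$, indexed by nonzero integers $p$ and $q$:
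\begin{equation}\label{eq:BS}
\BS(p,q)=\langle a,t\mid ta^pt^{-1}=a^q\rangle .
\end{equation}
Those with $|p|,|q|\neq1$ and $|p|\neq|q|$ are pairwise quasi-isometric by a theorem of Whyte \cite{Wh01}. Whether they are pairwise measure equivalent remained open until Gaboriau, Poulin, Tserunyan, Tucker-Drob and Wr\'obel proved that they are \cite[Theorem 1.2]{GPTTW}. The purpose of this article is to prove their theorem by elementary means, and with a stronger conclusion.

\begin{theorem}\label{thm:main}
Any two groups $\BS(p,q)$ with $|p|,|q|\neq1$ and $|p|\neq|q|$ are measure equivalent. In fact, they are uniformly measure equivalent.
\end{theorem}

Uniform measure equivalence, in the sense of Shalom \cite{Sh}, means that both cocycles of the coupling are bounded. The proof is self-contained apart from textbook facts: the Bass--Serre tree, covering spaces of graphs, the Schr\"oder--Bernstein theorem, and weak-$*$ compactness of probability measures. It does not assume Whyte's theorem, which it reproves.

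\subsection{Measure equivalence classification}
Infinite amenable countable groups form one measure equivalence class, by the work of Ornstein and Weiss \cite{OW} (see \cite{Fu}). For $|p|=|q|\geq2$ the group $\BS(p,q)$ is commensurable with $\F_2\times\Z$, and Kida \cite{Ki} proved that it is not measure equivalent to any group in Theorem~\ref{thm:main}. As in \cite{GPTTW}, the classification follows.

\begin{corollary}[{\cite[Theorem 1.3]{GPTTW}}]
The group $\BS(p,q)$ is measure equivalent to $\Z$ if $|p|=1$ or $|q|=1$, to $\F_2\times\Z$ if $|p|=|q|\geq2$, and to $\BS(2,3)$ in all other cases. These three classes are distinct.
\end{corollary}

A \textbf{$1$-GBS group} is the fundamental group of a finite graph of groups in which all vertex and edge groups are infinite cyclic. Our proof carries over to these groups.

\begin{theorem}[{\cite[Theorem 1.4]{GPTTW}}]\label{thm:GBS}
A $1$-GBS group is measure equivalent to $\Z$ if it is amenable, to $\F_2\times\Z$ if it is virtually $\F_r\times\Z$ with $r\geq2$, and to $\BS(2,3)$ in all other cases.
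\end{theorem}

\subsection{Related results}
Before \cite{GPTTW}, rigidity results for couplings between Baumslag--Solitar groups had been obtained by Kida \cite{Ki} and by Houdayer and Raum \cite{HR}. Forester \cite{Fo} had found the first nonamenable pairs that are measure equivalent without being commensurable.

The proof in \cite{GPTTW} reduces the problem to measure equivalence of nonunimodular locally compact groups, and then to a construction on type $\mathrm{III}_0$ equivalence relations. That construction uses Krieger flows, a refinement of Tserunyan's ergodic hyperfinite subgraph theorem \cite{Ts}, and Poulin's edge sliding theorem \cite{Po}. We need none of these tools. They also yield in \cite{GPTTW} a classification of treeable locally compact groups, which we do not address.

Several of our ideas come from earlier work. Edge sliding is a standard tool in the theory of cost \cite{Ga}. Its use for the present problem, together with the idea that nonunimodularity allows edges to be redistributed freely, comes from \cite{GPTTW,Po}. Here the redistribution rests on the known fact that any two nets in the hyperbolic plane differ by a bounded displacement \cite{DSS,Bo,Wh99}. Our two rounds of slides imitate the classical proof that two generating tuples of a group become Nielsen equivalent after stabilization. The passage from a map of trees to a map of groups is a discrete version of \cite[\S1]{Wh01}, which builds on \cite{FM}. The coupling is Gromov's space of quasi-isometries \cite[0.2.C$_2'$]{Gr}. Shalom \cite{Sh} observed that it carries an invariant measure when the groups are amenable, and we adapt his argument. Finally, actions of $\BS(p,q)$ are studied through their graphs of $\langle a\rangle$-orbits in \cite{FLMS,CGLS}, and Moon noticed that these groups have co-amenable free subgroups (see \cite[\S8]{AG}).

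What we add is a choice of co-amenable subgroups that makes the quotient graphs of all the groups comparable. Measure theory is then needed only for one averaging step.

\subsection{Outline of the proof of Theorem \ref{thm:main}}
Let $\Gamma$ and $\Gamma'$ be two of the groups, with Bass--Serre trees $T$ and $T'$.
\begin{enumerate}[(1),leftmargin=*]
\item It suffices to find a quasi-isometry $\Gamma\to\Gamma'$ that is equivariant under a co-amenable subgroup of $\Gamma$ (Section~\ref{sec:coupling}).
\item If two graphs are quasi-isometric to $\HH$ and have spare edges everywhere, then edge slides give an equivariant bi-Lipschitz bijection between their universal covers (Section~\ref{sec:slide}).
\item An explicit action of $\Gamma$ on $\Z^3$ has a co-amenable stabilizer $N$ for which $N\backslash T$ is such a graph (Section~\ref{sec:action}).
\item The resulting map $T\to T'$ changes height in $\HH$ by a bounded amount, so it lifts to the quasi-isometry required in (1) (Section~\ref{sec:proof}).
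\end{enumerate}

\section{Preliminaries}

\subsection{Graphs and coarse geometry}
Graphs are oriented and may have loops and multiple edges. An edge $e$ has origin $e^-$ and terminus $e^+$, and paths may cross it in either direction. We view a connected graph $Y$ as the metric space of its vertices $V(Y)$. Finitely generated groups carry left-invariant word metrics.

The word \emph{bounded} always means bounded uniformly over the family of points or edges in question. We use the usual criterion for a map between geodesic spaces or connected graphs to be a quasi-isometry: its image is coarsely dense, and a family of pairs is at bounded distance if and only if its image is.

We use the upper half-plane model of $\HH$. In it, a family of pairs $(z,z')$ is at bounded distance if and only if
\begin{equation}\label{eq:hyp}
\Bigl|\log\frac{\Im z}{\Im z'}\Bigr|\quad\text{and}\quad\frac{|\Re z-\Re z'|}{\Im z}\quad\text{are bounded.}
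\end{equation}

\subsection{Nets}
Let $M=\HH\times\R^d$ with $d\geq0$. Only $d=0$ is needed for Theorem~\ref{thm:main}. A \textbf{net} in $M$ is a set $P$ with a map $P\to M$, not necessarily injective, whose image is coarsely dense and such that, for each $r$, the balls of radius $r$ contain a bounded number of points of $P$.

\begin{lemma}[cf.\ \cite{DSS,Bo,Wh99}]\label{lem:nets}
Between any two nets $P$ and $Q$ in $M$ there is a bijection that moves points a bounded distance.
\end{lemma}

\begin{proof}
For an integer $m\geq2$, partition $\HH$ into the rectangles
\[
[jm^{n+1},(j+1)m^{n+1})\times[m^n,m^{n+1}),\qquad n,j\in\Z .
\]
Taking products with the cubes of a grid of side $m$ in $\R^d$ partitions $M$ into bounded, mutually isometric boxes. Their inradius tends to infinity with $m$, so we can fix $m$ such that every box contains a point of $Q$. Choose $r$ such that every box contains at most $m^r$ points of $P$.

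Directly under each box, $r$ levels down, lie $m^r$ boxes, and these collections are disjoint for different boxes. Send the points of $P$ in a box to points of $Q$ in distinct members of its collection. This is an injection $P\to Q$ with bounded displacement. By symmetry there is also one from $Q$ to $P$. The Schr\"oder--Bernstein construction gives a bijection that agrees at each point with the first injection or with the inverse of the second.
\end{proof}

\subsection{Measure equivalence and co-amenability}
Countable groups $\Gamma$ and $\Gamma'$ are \textbf{measure equivalent} \cite[0.5.E]{Gr} if they have commuting free measure-preserving actions on a nonzero standard $\sigma$-finite measure space, with fundamental domains $X_\Gamma$ and $X_{\Gamma'}$ of finite measure. They are \textbf{uniformly} measure equivalent if one can also arrange that each $\Gamma$-translate of $X_{\Gamma'}$ is covered by finitely many $\Gamma'$-translates of $X_{\Gamma'}$, and likewise with the groups exchanged. Measure equivalence is an equivalence relation, and a group is measure equivalent to its subgroups of finite index \cite{Fu}.

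A subgroup $N\leq\Gamma$ is \textbf{co-amenable} if there are nonempty finite sets $\Phi_i\subseteq N\backslash\Gamma$ with $|\Phi_i\gamma\smallsetminus\Phi_i|/|\Phi_i|\to0$ for every $\gamma\in\Gamma$. It is enough to check this on a generating set.

\section{Couplings from equivariant quasi-isometries}\label{sec:coupling}

\begin{proposition}\label{prop:coupling}
Let $\Gamma$ and $\Gamma'$ be finitely generated groups, with $\Gamma$ torsion-free. Let $N\leq\Gamma$ be co-amenable and let $\theta\colon N\to\Gamma'$ be a homomorphism. Suppose that some quasi-isometry $F_0\colon\Gamma\to\Gamma'$ satisfies $F_0(hg)=\theta(h)F_0(g)$ for all $h\in N$ and $g\in\Gamma$. Then $\Gamma$ and $\Gamma'$ are uniformly measure equivalent.
\end{proposition}

\begin{proof}
Let $\Omega$ be the set of maps $F\colon\Gamma\to\Gamma'$ that have $K$-dense image and satisfy
\[
K^{-1}d(g,h)-K\leq d(F(g),F(h))\leq K\,d(g,h)\qquad(g,h\in\Gamma),
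\]
where $K$ is so large that $F_0\in\Omega$. Give $\Omega$ the topology of pointwise convergence. The formulas $(\gamma F)(g)=F(\gamma^{-1}g)$ and $(\gamma'F)(g)=\gamma'F(g)$ define commuting actions of $\Gamma$ and $\Gamma'$ on $\Omega$ by homeomorphisms.

\emph{Fundamental domains.} By the lower bound above, the preimage under $F$ of a given ball lies in a finite set that depends only on the ball and on $F(1)$. Hence $K$-density passes to pointwise limits, and
\[
X_{\Gamma'}=\{F\in\Omega: F(1)=1\}
\]
is compact and open. It is a fundamental domain for the free action of $\Gamma'$.

Let $B\subseteq\Gamma'$ be the closed ball of radius $K$ about $1$. The set $F^{-1}(B)$ is finite and nonempty, and it is a locally constant, $\Gamma$-equivariant function of $F$. Since $\Gamma$ is torsion-free, it acts freely on its nonempty finite subsets, and therefore on $\Omega$. Choose a family $\mathcal A$ of orbit representatives for these subsets, each containing $1$. Then
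\[
X_\Gamma=\{F\in\Omega:F^{-1}(B)\in\mathcal A\}
\]
is a clopen fundamental domain for $\Gamma$. It lies in $BX_{\Gamma'}$, so it is compact.

\emph{The measure.} The group $\Gamma$ acts on the compact metrizable space $\Gamma'\backslash\Omega\cong X_{\Gamma'}$, and $N$ fixes the point $x_0=\Gamma'F_0$. Push the uniform probability measures on the sets $\Phi_i$ forward under $Ng\mapsto g^{-1}x_0$. Any weak-$*$ limit point $\nu$ is a $\Gamma$-invariant probability measure on $\Gamma'\backslash\Omega$. Regarding each $x\in\Gamma'\backslash\Omega$ as a subset of $\Omega$, put
\[
\mu(E)=\int|E\cap x|\,d\nu(x)\qquad(E\subseteq\Omega\text{ Borel}).
\]
This measure is invariant under both groups, $\mu(X_{\Gamma'})=1$, and $\mu(X_\Gamma)\leq|B|$. The coupling is uniform because both fundamental domains are compact and open.
\end{proof}

\section{Edge sliding between slack graphs}\label{sec:slide}

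The \textbf{path groupoid} of a graph is the free groupoid on its edges. Its objects are the vertices and its arrows are the reduced paths. Call two graphs with the same vertex set \textbf{boundedly equivalent} if there is an isomorphism of their path groupoids, fixing every vertex, such that it and its inverse send edges to paths of bounded length. This relation is transitive.

\begin{lemma}[Edge sliding]\label{lem:slide}
Consider two graphs on the same vertex set, with edge sets $C\sqcup D$ and $C\sqcup D_*$. Suppose there is a bijection $e\mapsto e_*$ from $D$ to $D_*$ such that $e^-$ is joined to $e_*^-$, and $e_*^+$ to $e^+$, by paths $\alpha_e$ and $\beta_e$ in $C$ of bounded length. Then the graphs are boundedly equivalent.
\end{lemma}

\begin{proof}
Fix the edges of $C$ and send $e\mapsto\alpha_ee_*\beta_e$. The inverse fixes the edges of $C$ and sends $e_*\mapsto\alpha_e^{-1}e\beta_e^{-1}$.
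\end{proof}

\begin{definition}
A \textbf{slack graph} in $M$ is a connected graph $Y$ of bounded degree, with a quasi-isometry $z\colon V(Y)\to M$ and a partition $C\sqcup D$ of its edges, such that:
\begin{enumerate}[(i)]
\item the endpoints of each edge of $D$ are joined by a path in $C$ of bounded length;
\item the origins of the edges of $D$ are coarsely dense.
\end{enumerate}
\end{definition}

By (i), the edges of $C$ form a connected spanning subgraph, and $z$ is a quasi-isometry for its metric too. If we place each edge $e$ at $z(e^-)$, then $V(Y)$, $C$ and $D$ are all nets in $M$. We also write $z$ for the induced map on the vertices of the universal cover of $Y$.

\begin{proposition}\label{prop:trees}
Let $(Y,z)$ and $(Y',z')$ be slack graphs in $M$, with universal covers $T$ and $T'$ and deck groups $N$ and $N'$. Then there are an isomorphism $\theta\colon N\to N'$ and a $\theta$-equivariant bi-Lipschitz bijection $f\colon V(T)\to V(T')$ such that $z'\circ f$ is at bounded distance from $z$.
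\end{proposition}

\begin{proof}
By Lemma~\ref{lem:nets} we may identify the vertex sets of $Y$ and $Y'$ so that $z$ and $z'$ are at bounded distance. Vertices at bounded distance in $M$ are then at bounded distance both in $C$ and in $C'$. The same lemma gives bijections $D\to C'$ and $C\to D'$ with bounded displacement. Consider the three graphs with edge sets
\[
C\sqcup D,\qquad C\sqcup C',\qquad D'\sqcup C'.
\]
We pass from the first to the second by sliding $D$ along $C$ onto $C'$, and from the second to the third by sliding $C$ along $C'$ onto $D'$. By Lemma~\ref{lem:slide}, $Y$ and $Y'$ are boundedly equivalent.

Fix a vertex $v_0$. Then $V(T)$ is the set of reduced paths in $Y$ starting at $v_0$, and the covering map takes a path to its endpoint. The group $N$ consists of the closed paths and acts by concatenation, and $d_T(\alpha,\beta)$ is the reduced length of $\alpha^{-1}\beta$. The same holds for $Y'$. So the isomorphism of path groupoids restricts to the required $f$ and $\theta$.
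\end{proof}

\section{An amenable action of \texorpdfstring{$\BS(p,q)$ on $\Z^3$}{BS(p,q) on Z3}}\label{sec:action}

For nonzero integers $p$ and $q$, put $\lambda=q/p$ and
\[
W_{p,q}=\{(j,j')\in\Z^2:\ 0\leq pj'-qj<|pq|\}.
\]
We view $W_{p,q}$ as a bipartite graph, with edges going from one copy of $\Z$ to another. Call an edge $(j,j')$ \textbf{spare} if $pj'=qj$. For example, $(pm,qm)$ is spare for every $m\in\Z$.

\begin{lemma}\label{lem:W}
\leavevmode
\begin{enumerate}[(a)]
\item The formula
\[
\tau_{p,q}(j,\,j'+qm)=(j',\,j+pm)\qquad\bigl((j,j')\in W_{p,q},\ m\in\Z\bigr)
\]
defines a permutation of $\Z^2$. If $\tau_{p,q}(j,k)=(j',k')$, then $\tau_{p,q}(j,k+q)=(j',k'+p)$ and
\begin{equation}\label{eq:tau}
|j'-\lambda j|<|q|,\qquad|k'-\lambda^{-1}k|<|p| .
\end{equation}
\item Suppose that $|p|+|q|<|pq|$. Then any two consecutive vertices $j,j+1$ of the first copy of $\Z$ have a common neighbor, and the endpoints of each spare edge are joined by a path of three edges that are not spare.
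\end{enumerate}
\end{lemma}

\begin{proof}
(a) The neighbors of a given $j$ are $|q|$ consecutive integers, and the neighbors of a given $j'$ are $|p|$ consecutive integers. Hence $(j,j'+qm)$ and $(j',j+pm)$ each run through $\Z^2$ exactly once. Replacing $m$ by $m+1$ gives the identity. The bounds hold because $j'-\lambda j=(pj'-qj)/p$ and $k'-\lambda^{-1}k=-(pj'-qj)/q$.

(b) The vertex $j'$ is adjacent to both $j$ and $j+1$ exactly when $pj'$ lies in a certain interval of length $|pq|-|q|$. This length exceeds $|p|$, so such a $j'$ exists. Now let $(j,j')$ be spare, and let $\epsilon$ and $\delta$ be the signs of $p$ and $q$. On the pairs $(j,j'+\epsilon)$, $(j-\delta,j'+\epsilon)$ and $(j-\delta,j')$, the linear form defining $W_{p,q}$ takes the values $|p|$, $|p|+|q|$ and $|q|$. These pairs form the required path.
\end{proof}

For the rest of this section let $\Gamma=\BS(p,q)$ with $|p|,|q|\neq1$ and $|p|\neq|q|$. Then $|\lambda|\neq1$ and $|p|+|q|<|pq|$. The Bass--Serre tree $T$ has vertex set $\Gamma/\langle a\rangle$ and edge set $\Gamma/\langle a^q\rangle$, where $g\langle a^q\rangle$ goes from $g\langle a\rangle$ to $gt\langle a\rangle$ \cite{Se}. Its vertex stabilizers are infinite cyclic, so $\Gamma$ is torsion-free.

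By Lemma~\ref{lem:W}(a), the permutations
\begin{equation}\label{eq:action}
(n,j,k)\cdot a=(n,j,k+1),\qquad(n,j,k)\cdot t=(n+1,\tau_{p,q}(j,k))
\end{equation}
satisfy $a^qt=ta^p$. They therefore define a right action of $\Gamma$ on $S=\Z^3$. Let $N$ be the stabilizer of $s_0=(0,0,0)$.

Let $Y$ be the graph with vertex set $S/\langle a\rangle$ and edge set $S/\langle a^q\rangle$, where $s\langle a^q\rangle$ goes from $s\langle a\rangle$ to $st\langle a\rangle$. Concretely, the vertices are the pairs $(n,j)$, and there is one edge from $(n,j)$ to $(n+1,j')$ for each $(j,j')\in W_{p,q}$. We call $\{n\}\times\Z$ a \textbf{row}. Let $D$ be the set of spare edges, let $C$ be its complement, and put
\[
z(n,j)=j\lambda^{-n}+i\,|\lambda|^{-n}\in\HH .
\]

\begin{proposition}\label{prop:model}
\leavevmode
\begin{enumerate}[(a)]
\item $Y$ is a slack graph in $\HH$.
\item $T$ is the universal cover of $Y$, with deck group $N$.
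\item $N$ is co-amenable in $\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By \eqref{eq:hyp} and \eqref{eq:tau}, adjacent vertices have images at bounded distance. The image of $z$ is coarsely dense because $|\lambda|\neq1$.

Suppose that $z(n,j)$ and $z(n',j')$ are at bounded distance. Then $|n-n'|$ is bounded, and a path of $|n-n'|$ edges leads from $(n,j)$ to some vertex $(n',j'')$. Its image is at bounded distance from $z(n',j')$, so $|j'-j''|$ is bounded by \eqref{eq:hyp}. By Lemma~\ref{lem:W}(b), a path of $2|j'-j''|$ edges joins $(n',j'')$ to $(n',j')$. Thus $Y$ is connected and $z$ is a quasi-isometry. Condition (i) holds by Lemma~\ref{lem:W}(b), and (ii) holds because a spare edge starts at each vertex $(n,pm)$.

(b) Since $Y$ is connected, the action on $S$ is transitive. So $g\mapsto s_0g$ identifies $N\backslash\Gamma$ with $S$, and $N\backslash T$ with $Y$. No nonzero power of $a$ fixes a point of $S$. Hence $N$ meets each conjugate of $\langle a\rangle$ trivially, that is, $N$ acts freely on $T$.

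(c) Let $\Phi$ be the union of the sets
\[
Q_n=\{(n,j,k):\ |j|\leq L|\lambda|^n,\ |k|\leq L|\lambda|^{-n}\}
\]
over $0\leq n<R$. Fix $R$ and let $L\to\infty$. Each $Q_n$ has $4L^2+O(L)$ points. All but $O(L)$ of them are sent into $Q_n$ by $a$ and, by \eqref{eq:tau}, into $Q_{n+1}$ by $t$. So the proportion of $\Phi$ that $a$ or $t$ moves out of $\Phi$ is at most $1/R+o(1)$. Since $R$ is arbitrary, $N$ is co-amenable.
\end{proof}

The action also provides coordinates on $\Gamma$. For $g\in\Gamma$ with $s_0g=(n,j,k)$, put
\[
v(g)=g\langle a\rangle\in V(T),\qquad w(g)=|\lambda|^n,\qquad y(g)=\lambda^nk .
\]
The functions $w$ and $y$ are invariant under left multiplication by $N$. The weight $w(g)=1/\Im z(v(g))$ depends only on the coset $v(g)$, and $y$ maps this coset bijectively onto $w(g)\Z$.

\begin{lemma}\label{lem:metric}
A family of pairs $(g,h)$ in $\Gamma$ is at bounded distance if and only if $d_T(v(g),v(h))$ and $|y(g)-y(h)|/w(g)$ are both bounded.
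\end{lemma}

\begin{proof}
We have $|y(ga)-y(g)|=w(g)$, and \eqref{eq:tau} gives $|y(gt)-y(g)|<|q|\,w(g)$. So right multiplication by a generator or its inverse moves $v$ by at most $1$, changes $w$ by a bounded factor, and changes $y$ by a bounded multiple of $w$. This proves the forward implication.

Conversely, suppose that the two quantities are bounded. Each neighbor of $v(g)$ in $T$ contains an element $ga^rt^{\pm1}$ with $0\leq r<\max(|p|,|q|)$. Iterating, we find $g_1\in v(h)$ at bounded distance from $g$. By the previous paragraph, $w(g_1)=w(h)$ is comparable to $w(g)$, and $|y(g_1)-y(g)|/w(g)$ is bounded. Hence $h=g_1a^m$, where $|m|=|y(h)-y(g_1)|/w(h)$ is bounded.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $\Gamma$ and $\Gamma'$ be two groups as in the theorem. Apply Section~\ref{sec:action} to both, and mark the objects attached to $\Gamma'$ with primes. Propositions~\ref{prop:model} and~\ref{prop:trees} give an isomorphism $\theta\colon N\to N'$ and a $\theta$-equivariant bi-Lipschitz bijection $f\colon V(T)\to V(T')$ with $z'\circ f$ at bounded distance from $z$. By \eqref{eq:hyp},
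\begin{equation}\label{eq:weights}
w'(f(v))/w(v)\ \text{ is bounded away from $0$ and $\infty$.}
\end{equation}
For $g\in\Gamma$, let $F(g)$ be the unique element of the coset $f(v(g))$ such that
\[
0\leq y(g)-y'(F(g))<w'(f(v(g))).
\]
By uniqueness, $F(hg)=\theta(h)F(g)$ for all $h\in N$.

We check that $F$ is a quasi-isometry. For a family of pairs $(g,h)$, the distance $d_T(v(g),v(h))$ is bounded if and only if $d_{T'}(v'(F(g)),v'(F(h)))$ is. In that case the weights of $g$, $h$, $F(g)$ and $F(h)$ are all comparable by \eqref{eq:weights}, so $y(g)-y(h)$ and $y'(F(g))-y'(F(h))$ differ by a bounded multiple of $w(g)$. By Lemma~\ref{lem:metric}, the pairs $(g,h)$ are at bounded distance if and only if the pairs $(F(g),F(h))$ are. Next, given $g'\in\Gamma'$, choose $g$ in the coset $f^{-1}(v'(g'))$ with $|y(g)-y'(g')|<w(g)$. Then $F(g)$ is at bounded distance from $g'$, again by \eqref{eq:weights} and Lemma~\ref{lem:metric}. So the image of $F$ is coarsely dense.

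Since $N$ is co-amenable, Proposition~\ref{prop:coupling} shows that $\Gamma$ and $\Gamma'$ are uniformly measure equivalent.\qed

\section{Proof of Theorem \ref{thm:GBS}}

The first two cases follow from \cite{OW} and from commensurability. Let $\Gamma$ be a $1$-GBS group that is neither amenable nor virtually $\F_r\times\Z$. We repeat the construction of Section~\ref{sec:action}, with the rows indexed by an abelian cover of the graph of groups.

\subsection{Labelled graphs}
The group $\Gamma$ is described by a finite connected graph $A$ whose edges $b$ carry pairs $(p_b,q_b)$ of nonzero integers. Consider the groupoid generated by a loop $a_u$ at each vertex $u$ and an arrow $t_b$ from $b^-$ to $b^+$ for each edge $b$, with the relations
\[
a_{b^-}^{q_b}\,t_b=t_b\,a_{b^+}^{p_b}.
\]
Let $G$ be the set of its arrows that start at a base vertex $u_0$, with the word metric given by right multiplication by generators. Then $\Gamma\subseteq G$ is the group of arrows that also end at $u_0$. It is torsion-free, and its Bass--Serre tree $T$ has vertices $g\langle a_u\rangle$ and edges $(g\langle a_{b^-}^{q_b}\rangle,b)$ with $g\in G$ \cite{Se}. The action of $\Gamma$ on $G$ is free and has finitely many orbits. So the inclusion $\Gamma\subseteq G$ is a quasi-isometry with a $\Gamma$-equivariant coarse inverse.

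The \textbf{modulus} of a closed path in $A$ is the product of the numbers $(q_b/p_b)^{\pm1}$ along it. For nonamenable $\Gamma$ this defines a homomorphism $\Gamma\to\mathbf Q^\times$ that does not depend on $A$ and is compatible with passing to finite-index subgroups \cite[\S2]{Le}. If its image lies in $\{\pm1\}$, then $\Gamma$ is virtually $\F_r\times\Z$ with $r\geq2$ \cite[Proposition 2.6]{Le}. After passing to a subgroup of index at most $2$, we may therefore assume:
\begin{enumerate}
\item[(A1)] all moduli are positive, and some modulus is different from $1$.
\end{enumerate}
Call an edge \textbf{thick} if $|p_b|+|q_b|<|p_bq_b|$. We may also assume:
\begin{enumerate}
\item[(A2)] some edge of $A$ is thick.
\end{enumerate}
To see this, collapse non-loop edges with a label $\pm1$ until none is left. By (A1), some edge $c$ has $|p_c|\neq|q_c|$. If $c$ is not thick, then it has a label $\pm1$, so it is a loop at some vertex $u$. Reversing it if necessary, we can write its relation as $t_ca_ut_c^{-1}=a_u^m$ with $|m|\geq2$. Since $\Gamma$ is nonamenable, there is another edge $b$ at $u$, say with $b^-=u$. Replacing the generator $t_b$ by $t_c^2t_b$ multiplies $q_b$ by $m^2$. If $b$ is a loop, we do the same at its other end; if it is not, then $|p_b|\geq2$ already. In both cases $b$ becomes thick.

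\subsection{Slack graphs from abelian covers}
Call a connected regular cover $\hat A\to A$ \textbf{admissible of rank $d+1$} if its deck group is $\Z^{d+1}$ and all its closed paths have modulus $1$.

\begin{proposition}\label{prop:GBS}
If two labelled graphs satisfy \textup{(A1)} and \textup{(A2)} and have admissible covers of the same rank, then their groups are measure equivalent.
\end{proposition}

\begin{proof}
Let $\hat A\to A$ be admissible of rank $d+1$. There is a function $\ell\colon V(\hat A)\to\R^\times$ with $\ell(b^+)=(q_b/p_b)\,\ell(b^-)$ for each edge $b$ of $\hat A$; it will replace $n\mapsto\lambda^n$. By (A1), the deck group multiplies $\ell$ by a nontrivial character $\chi\colon\Z^{d+1}\to\R_{>0}$. Choose a homomorphism $\psi\colon\Z^{d+1}\to\R^d$ such that $(\log\chi,\psi)$ embeds $\Z^{d+1}$ as a lattice in $\R^{d+1}$, and a $\psi$-equivariant map $\xi\colon V(\hat A)\to\R^d$. The map $(\log|\ell|,\xi)$ is equivariant for proper cocompact actions, so it is a quasi-isometry $\hat A\to\R^{d+1}$.

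As in \eqref{eq:action}, the groupoid acts on the right on $S=V(\hat A)\times\Z^2$ by
\[
(u,j,k)\cdot a_u=(u,j,k+1),\qquad(b^-,j,k)\cdot t_b=(b^+,\tau_{p_b,q_b}(j,k)).
\]
Here $u$ and $b$ belong to $\hat A$, and $a_u$ and $t_b$ are the generators attached to their images in $A$. Fix $s_0\in S$ over $u_0$, and let $N\leq\Gamma$ be its stabilizer. The graph $Y$ now has a row $\{u\}\times\Z$ over each vertex $u$ of $\hat A$, and a copy of $W_{p_b,q_b}$ over each edge $b$. Let $D$ consist of the spare edges that lie over thick edges, and put
\[
z(u,j)=\Bigl(\frac{j}{\ell(u)}+\frac{i}{|\ell(u)|},\ \xi(u)\Bigr)\in\HH\times\R^d .
\]
We verify the three assertions of Proposition~\ref{prop:model}, with $\HH\times\R^d$ in place of $\HH$.

(a) The map $z$ is Lipschitz by \eqref{eq:tau}, and its image is coarsely dense because that of $(\log|\ell|,\xi)$ is. Suppose that two vertices have images at bounded distance. Then their rows lie over vertices at bounded distance in $\hat A$. Paths in $\hat A$ lift to $Y$ from any starting vertex, and thick edges are coarsely dense in $\hat A$ by (A2). So paths of bounded length lead from both vertices into a common row over the origin of a thick edge. There the coordinates $j$ differ by a bounded amount, by \eqref{eq:hyp}, and Lemma~\ref{lem:W}(b) gives a path of bounded length between them. Thus $Y$ is connected and $z$ is a quasi-isometry. The set $D$ satisfies (i) by Lemma~\ref{lem:W}(b), and (ii) by the coarse density of thick edges.

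(b) Connectedness of $Y$ gives $S=N\backslash G$ and $Y=N\backslash T$. The group $N$ acts freely on $T$ because no nonzero power of any $a_u$ has a fixed point in $S$.

(c) The coset space $N\backslash\Gamma$ is the part of $S$ over $u_0$. The fiber of $u_0$ in $\hat A$ is a copy of $\Z^{d+1}$, on which $\Gamma$ acts by translations. For each vertex $u$ of $\hat A$, the set
\[
Q_u=\{(u,j,k):\ |j|\leq L|\ell(u)|,\ |k|\leq L/|\ell(u)|\}
\]
has $4L^2+O(L)$ points. For $u$ in the fiber and $\gamma\in\Gamma$, applying \eqref{eq:tau} letter by letter shows that $\gamma$ sends all but $O(L)$ points of $Q_u$ into $Q_{u\gamma}$. Taking the union of the $Q_u$ over a large cube in the fiber, and then $L$ large, shows that $N$ is co-amenable.

For $g\in G$ with $s_0g=(u,j,k)$, put $v(g)=g\langle a_u\rangle$, $w(g)=|\ell(u)|$ and $y(g)=\ell(u)k$. Since there are finitely many generators, Lemma~\ref{lem:metric} holds for $G$ with the same proof. Two labelled graphs with admissible covers of the same rank give slack graphs in the same space $\HH\times\R^d$. The argument of Section~\ref{sec:proof} then gives an $N$-equivariant quasi-isometry $G\to G'$, and hence one from $\Gamma$ to $\Gamma'$. Now Proposition~\ref{prop:coupling} applies.
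\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:GBS}]
Let $r$ be the first Betti number of $A$; by (A1) it is at least $1$. The maximal abelian cover of $A$ is admissible of rank $r$. Let $A_r$ be the graph with one vertex and $r$ loops, each labelled $(2,3)$. It satisfies (A1) and (A2), and its maximal abelian cover is admissible of rank $r$. Its infinite cyclic cover, defined by sending each loop to $1\in\Z$, is admissible of rank $1$. By Proposition~\ref{prop:GBS}, $\Gamma$ is measure equivalent to the group of $A_r$, and that group is measure equivalent to the group of $A_1$, which is $\BS(2,3)$.
\end{proof}

\begin{thebibliography}{GPTTW26}

\bibitem[AG23]{AG} P.~Azuelos and D.~Gaboriau, \emph{Perfect kernel and dynamics: from Bass--Serre theory to hyperbolic groups}, arXiv:2308.05954.

\bibitem[BS62]{BS} G.~Baumslag and D.~Solitar, \emph{Some two-generator one-relator non-Hopfian groups}, Bull. Amer. Math. Soc. \textbf{68} (1962), 199--201.

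\bibitem[Bog97]{Bo} O.~V. Bogopolski, \emph{Infinite commensurable hyperbolic groups are bi-Lipschitz equivalent}, Algebra and Logic \textbf{36} (1997), 155--163.

\bibitem[CGLS22]{CGLS} A.~Carderi, D.~Gaboriau, F.~Le~Ma\^itre, and Y.~Stalder, \emph{On the space of subgroups of Baumslag--Solitar groups I: perfect kernel and phenotype}, arXiv:2210.14990.

\bibitem[DSS95]{DSS} W.~A. Deuber, M.~Simonovits, and V.~T. S\'os, \emph{A note on paradoxical metric spaces}, Studia Sci. Math. Hungar. \textbf{30} (1995), 17--23.

\bibitem[FM98]{FM} B.~Farb and L.~Mosher, \emph{A rigidity theorem for the solvable Baumslag--Solitar groups}, Invent. Math. \textbf{131} (1998), 419--451.

\bibitem[FLMS20]{FLMS} P.~Fima, F.~Le~Ma\^itre, S.~Moon, and Y.~Stalder, \emph{A characterization of high transitivity for groups acting on trees}, arXiv:2003.11116.

\bibitem[For24]{Fo} M.~Forester, \emph{Incommensurable lattices in Baumslag--Solitar complexes}, J. Lond. Math. Soc. (2) \textbf{109} (2024), e12879.

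\bibitem[Fur11]{Fu} A.~Furman, \emph{A survey of measured group theory}, Geometry, rigidity, and group actions, Univ. Chicago Press, 2011, 296--374.

\bibitem[Gab00]{Ga} D.~Gaboriau, \emph{Co\^ut des relations d'\'equivalence et des groupes}, Invent. Math. \textbf{139} (2000), 41--98.

\bibitem[GPTTW26]{GPTTW} D.~Gaboriau, A.~Poulin, A.~Tserunyan, R.~Tucker-Drob, and K.~Wr\'obel, \emph{The measure equivalence classification of Baumslag--Solitar groups}, arXiv:2610.34323.

\bibitem[Gro93]{Gr} M.~Gromov, \emph{Asymptotic invariants of infinite groups}, Geometric group theory, Vol.~2, London Math. Soc. Lecture Note Ser. 182, Cambridge Univ. Press, 1993.

\bibitem[HR15]{HR} C.~Houdayer and S.~Raum, \emph{Baumslag--Solitar groups, relative profinite completions and measure equivalence rigidity}, J. Topol. \textbf{8} (2015), 295--313.

\bibitem[Kid14]{Ki} Y.~Kida, \emph{Invariants of orbit equivalence relations and Baumslag--Solitar groups}, Tohoku Math. J. (2) \textbf{66} (2014), 205--258.

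\bibitem[Lev07]{Le} G.~Levitt, \emph{On the automorphism group of generalized Baumslag--Solitar groups}, Geom. Topol. \textbf{11} (2007), 473--515.

\bibitem[OW87]{OW} D.~Ornstein and B.~Weiss, \emph{Entropy and isomorphism theorems for actions of amenable groups}, J. Analyse Math. \textbf{48} (1987), 1--141.

\bibitem[Pou26]{Po} A.~Poulin, \emph{Elasticity of free type III actions of free groups}, J. Topol. Anal. \textbf{18} (2026), 1477--1487.

\bibitem[Ser80]{Se} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem[Sha04]{Sh} Y.~Shalom, \emph{Harmonic analysis, cohomology, and the large-scale geometry of amenable groups}, Acta Math. \textbf{192} (2004), 119--185.

\bibitem[Tse22]{Ts} A.~Tserunyan, \emph{Pointwise ergodic theorem for locally countable quasi-pmp graphs}, J. Mod. Dyn. \textbf{18} (2022), 609--655.

\bibitem[Why99]{Wh99} K.~Whyte, \emph{Amenability, bi-Lipschitz equivalence, and the von Neumann conjecture}, Duke Math. J. \textbf{99} (1999), 93--112.

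\bibitem[Why01]{Wh01} K.~Whyte, \emph{The large scale geometry of the higher Baumslag--Solitar groups}, Geom. Funct. Anal. \textbf{11} (2001), 1327--1343.

\end{thebibliography}

\end{document}
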